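\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Qb{\overline{\Q}}\def\Hh{\mathfrak H}\def\GG{\mathbb G}
\def\M{\mathsf M}\def\T{\mathcal T}\def\FF{\mathcal F}\def\Fb{\overline F}
\def\s{\sigma}\def\om{\omega}\def\ka{\kappa}\def\Gt{\widetilde\Gamma}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}\newtheorem*{corollary*}{Corollary}

\begin{document}
\title[Quasimodular linear differential equations]
{Quasimodular Linear Differential Equations\\ and Integral $q$-Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $q$-series with integer coefficients of polynomial growth that satisfy a linear differential equation whose coefficients are arbitrary polynomials in $q$, $E_2$, $E_4$ and $E_6$. They are finite sums of quasimodular forms on congruence subgroups, of integral or half-integral weight, multiplied by rational functions of a root of $q$. No transformation law is assumed, either for the series or for the equation. We also treat quotients of solutions. Consequences include the logarithmic form of the unbounded denominators conjecture, and the fact that linear extensions of Ramanujan's system give no new input for Nesterenko's method.
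\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Modular linear differential equations (MLDEs) are used to recognize and classify generating functions, notably characters of vertex operator algebras. The solutions that matter are those with integral $q$-expansions, and one wants to know what kind of functions these are.

Nagatomo, Sakai and Zagier \cite{NSZ} described exactly which operators $\sum a_rD^r$ with quasimodular coefficients are modular. Very few are: for operators acting in a given positive weight, $a_0$ determines all the other coefficients. Here we drop these constraints, allow mixed weights, and let $q$ itself occur in the coefficients. The modular group then no longer acts on the solutions. We show that a solution with integer coefficients of polynomial growth is nevertheless built from $q$ and quasimodular forms on a congruence subgroup (Theorems~\ref{T1} and~\ref{T2}). This bears on several earlier results and questions.
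\begin{itemize}
\item If the $a_r$ involve only $q$, such a solution is rational by the P\'olya--Carlson theorem \cite{Car}.
\item If the operator is modular and $\tau\mapsto\tau+1$ acts semisimply on the solutions, one has the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}. This is the closest earlier result, and we use its scalar case. Their Question~7.4.3, on the non-semisimple case, is a further special case of Theorem~\ref{T1}.
\item Zudilin and Fonseca asked whether Nesterenko's transcendence method applies to any functions essentially different from $q,E_2,E_4,E_6$ (see \cite[\S\S1.2,\,1.4]{Fon}). Under Nesterenko's growth condition, Theorem~\ref{T2} shows that there are none in any Picard--Vessiot extension of $\C(q,E_2,E_4,E_6)$. We do not settle the question for arbitrary non-linear equations.
\end{itemize}

Sections~\ref{S2} and~\ref{S3} give the definitions, some examples and the structure theorems. The proof then has two halves. In Sections~\ref{S4} and~\ref{S5}, a $p$-adic counting argument shows that every translate $f(\tau+a)$, $a\in\Q$, of an integral solution is algebraic over the differential field of $f$. As a result, a central extension of $SL_2(\Q)$ acts on the Lie algebra of the differential Galois group. In Sections~\ref{S6}--\ref{S8} we show that this symmetry forces $f$ to be algebraic over $\C(q,E_2,E_4,E_6)$, and we identify it. Section~\ref{S9} removes denominators, and Section~\ref{S10} returns to MLDEs.

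\section{Review of basic definitions}\label{S2}

Let $\Hh$ be the upper half-plane, $q=e^{2\pi i\tau}$, $D=q\,d/dq$ and $\Delta=\eta^{24}$. We have $D\Delta=E_2\Delta$ and
\[
DE_2=\frac{E_2^2-E_4}{12},\qquad DE_4=\frac{E_2E_4-E_6}3,\qquad DE_6=\frac{E_2E_6-E_4^2}2 .
\]
Put $R_0=\C[q,E_2,E_4,E_6]$ and let $F_0$ be its field of fractions. The four generators are algebraically independent \cite{Mah}. We use two theorems of Nesterenko \cite{Nes}.
\begin{itemize}
\item[(N1)] Every non-zero $D$-stable prime ideal of $R_0$ contains $q\Delta$.
\item[(N2)] At every $\tau\in\Hh$, at least three of the numbers $q,E_2,E_4,E_6$ are algebraically independent over $\Q$.
\end{itemize}
By (N1), the ring $R_0[1/q\Delta]$ is \emph{$D$-simple}, that is, it has no non-trivial $D$-stable ideal.

A \emph{quasimodular linear differential equation} (QMLDE) is an equation $\sum a_rD^ry=0$ with $a_r\in R_0$ not all zero. A meromorphic function on $\Hh$ is \emph{of linear type} if on some disc it is a quotient of two solutions of QMLDEs. By analytic continuation, any disc avoiding a certain discrete set will then do. These functions form a differential field, and any finitely many of them lie in a Picard--Vessiot extension of $F_0$. For differential Galois theory and the formal theory of differential modules we refer to \cite{PS}.

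Let $\T_m$ be the ring of \emph{tempered series} $\sum_{n\ge0}a_nq^{n/m}$. By this we mean that the $a_n$ are algebraic integers in a number field and that all their conjugates are bounded by a polynomial in $n$. Let $\FF$ be the union of the fraction fields of the $\T_m$. Its elements are both Puiseux series over $\Qb$ and meromorphic functions on $\Hh$. We write $\Fb$ for the algebraic closure of $F_0$ in the field of complex Puiseux series. Puiseux series over $\Qb$ are linearly disjoint from $\C$ over $\Qb$, so for them algebraic dependence over $\C$ and over $\Qb$ mean the same thing.

\section{Examples and structure theorems}\label{S3}

Every function algebraic over $F_0$ satisfies a QMLDE. Examples with integer coefficients are $\prod(1-q^n)=q^{-1/24}\eta$ and $(1-q)^{-1}\sum_{n\in\Z}q^{n^2}$. There are also many transcendental solutions, such as iterated integrals of quasimodular forms, or the solutions of $D^2y=cE_2^2y$ for general $c$. Our main result says that these never have integer coefficients of polynomial growth.

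\begin{theorem}\label{T1}
Let $f$ be a Puiseux series such that $\Delta^nf$ is tempered for some $n\ge0$. Then $f$ satisfies a QMLDE if and only if, for some $N$, it is a finite sum
\[
f=\sum_i r_i(q^{1/N})\,f_i(\tau),
\]
where the $r_i$ are rational functions and the $f_i$ are weakly holomorphic quasimodular forms of integral or half-integral weight on $\Gamma(N)$.
\end{theorem}

Explicitly, each $f_i$ can be taken to be $u\,\eta^aE_2^b$, with $a\in\Z$, $b\ge0$, and $u$ a modular function on $\Gamma(N)$ without poles in $\Hh$. We deduce Theorem~\ref{T1} from a statement about fields.

\begin{theorem}\label{T2}
An element of $\FF$ is of linear type if and only if, for some $N$, it is a rational function of $q^{1/N}$, $E_2$, $\eta$ and modular functions on $\Gamma(N)$.
\end{theorem}

In both theorems only the ``only if'' part needs proof. The growth condition cannot be weakened to convergence in $\Hh$. Indeed, $f=\prod(1-q^n)^{-n^2}$ has integer coefficients and satisfies $240\,Df=(E_4-1)f$, but $\log f(iy)$ grows like $y^{-3}$ as $y\to0$.

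The nature of non-modular solutions, in particular of mixed mock modular ones, is discussed in \cite[\S4]{NSZ}; see also \cite{MR}. Under the integrality and growth hypothesis, Theorem~\ref{T1} leaves no room for new transcendents of that kind. It also applies to every polynomial in iterated integrals of quasimodular forms that has an integral $q$-expansion. For a single integral, compare the folklore conjecture recorded in \cite{PZ}.

\section{The action of $SL_2(\Q)$}\label{S4}

Let $\M$ be the field of all modular functions on subgroups of finite index in $SL_2(\Z)$, congruence or not. Fix $m\ge1$ and put $z=q^{1/m}$ and $\om=\eta^{2/m}$, so that $\om$ has weight $1/m$. Define
\[
A'=\M[E_2,\om^{\pm1}],\qquad A=A'[z^{\pm1}],
\]
with fraction fields $F'$ and $F=F_m$. The elements $E_2,\om,z$ are algebraically independent over $\M$, and $F$ is a Galois extension of $F_0$. The ring $A'$ is graded by weight, and \emph{depth} means degree in $E_2$. A \emph{prime} is an irreducible element of $A$ or $A'$, up to units.

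Consider pairs $g=(\gamma,\phi)$, with $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Q)$ and $\phi$ a holomorphic $m$th root of $c\tau+d$. Such a pair defines an automorphism of $A$ by
\[
gh=\phi^{-i}\,h\circ\gamma\quad(h\in\M\om^i),\qquad
gE_2=\frac{E_2(\gamma\tau)}{(c\tau+d)^2}-\frac{6c}{\pi i(c\tau+d)},\qquad gz=z .
\]
Here $gE_2-E_2\in\M\om^{2m}$. This is the slash operator on almost holomorphic completions, so it commutes with $D$. The upper and lower unipotent subgroups lift uniquely, and we write $n(a)$ and $n^-(a)$ for the lifts.

Let $G$ be the group that these lifts generate. It is a finite central extension of $SL_2(\Q)$, and it is perfect because $n(a)$ is conjugate to $n(4a)$. Let $\Gt\subset G$ be the preimage of $SL_2(\Z)$. Each element of $F$ is fixed by a subgroup of finite index in $\Gt$.

For $a\in\Q$, let $\rho_a$ fix $A'$ and multiply $z$ by $e^{2\pi ia/m}$. Put $\GG=G\times\{\rho_a\}$. Then $\s_a=n(a)\rho_a$ is the translation $\tau\mapsto\tau+a$, which also acts on $\FF$ and on all Puiseux series. The groups $G$ and $\GG$ have no non-zero homomorphism to $\R$. Being generated by divisible groups, they act trivially on any finite set.

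\begin{lemma}\label{L1}
{\rm(a)} The $\s_a$ together with one $n^-(b)$, $b\ne0$, generate $\GG$.

{\rm(b)} The rings $A$ and $A'$ are $D$-simple.

{\rm(c)} Let $H\subset\GG$ be a subgroup containing some $n^-(b)$, $b\neq0$, and containing $\s_a$ for arbitrarily small $a>0$. Then $H$ fixes no prime and no non-constant element of $A$.

{\rm(d)} A finite $\GG$-stable set of primes is empty, and $F^{\GG}=(F')^G=\C$.
\end{lemma}

\begin{proof}
(a) The subgroup generated maps onto $SL_2(\Q)$, and the kernel of $\GG\to SL_2(\Q)$ is central. So the subgroup contains $[\GG,\GG]=G$, and hence every $\rho_a$.

(b) A non-zero ideal of $A$ meets $R_0$ non-trivially, so (N1) applies. The case of $A'$ follows.

(c) The group $[H,H]\subset G$ has dense image in $SL_2(\R)$. Take an element of $A'$ of pure weight fixed by it. Its leading coefficient in $E_2$ is a meromorphic form invariant under $SL_2(\R)$, hence a constant. If the depth were positive, the next coefficient would give an invariant $E_2+h$ with $h\in\M\om^{2m}$. This would obey the transformation law of $E_2$ under all of $SL_2(\R)$, which is impossible because translations make it constant. So an $H$-invariant element of $A$ lies in $\C[z^{\pm1}]$, and the $\s_a$ make it constant.

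Now order monomials lexicographically, first by depth. A prime can be normalized to have leading term $E_2^r$. If it is fixed up to units, it is then fixed exactly, which is impossible.

(d) Each prime in the set is fixed, so (c) applies. For the second statement, apply this to the denominator of an invariant.
\end{proof}

By (b), $D$ raises the order of a pole at any prime by exactly one. We shall often use the analogue of (d) for points: a closed discrete subset of $\Hh$ stable under $SL_2(\Q)$ is empty.

The \emph{interior places} of $F$ are the primes of $A$ together with the points of $\Hh$. A point defines a valuation on $A$ by the minimal order of the coefficients there. A finite extension of $F$ ramifies at finitely many primes and at a closed discrete set of points.

\begin{lemma}\label{L2}
A finite extension of $F_m$ that is unramified at all interior places is contained in $F_{m'}$ for some $m'$.
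\end{lemma}

\begin{proof}
By purity, it defines an \'etale cover of $\mathbb A^1\times(\mathbb A^1\smallsetminus0)^2$ over $\M$. Geometrically, such a cover is dominated by a Kummer cover. So its compositum with a suitable $F_{m'}$ is $\M'F_{m'}$, with $\M'/\M$ finite and unramified at all points of $\Hh$. Then $\M'$ comes from an unramified cover of an open modular curve, and therefore $\M'=\M$.
\end{proof}

\section{Rational translates of an integral solution}\label{S5}

In this section $C$ denotes constants that may change from line to line, and $\ord$ is the order in $z$. We first need a zero estimate of Nesterenko's type. A crude exponent suffices.

\begin{lemma}\label{L3}
Let $x_1,\dots,x_n\in\FF$ be of linear type. There is a $C$ such that $\ord P(x)\le d^C$ for all $d\ge2$ and all complex polynomials $P$ of degree at most $d$ with $P(x)\ne0$.
\end{lemma}

\begin{proof}
Enlarge the list so that it generates a differential field containing $F_0$. Replace any $x_i$ that has a pole at $z=0$ by its inverse, and put $B=\C[x]$.

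A Picard--Vessiot ring over $F_0$ is $D$-simple. Together with (N1), this shows that $B$ lies in a finitely generated $D$-simple domain $B'$. Choose $s\ne0$ in $B$ such that $sD(B)\subset B$ and the image of $\operatorname{Spec}B'$ contains $\{s\ne0\}$. Then $B[1/s]$ is $D$-simple, since a non-trivial stable ideal would generate one in $B'[1/s]$.

Thus at a point of $\operatorname{Spec}B$ with $s\ne0$, the polynomial vector field $\xi=sD$ does not vanish, and $P$ does not vanish identically on the trajectory. By Gabrielov's theorem \cite{Gab}, the multiplicity of $P$ on such a trajectory is at most $\mu=d^C$, uniformly in the point. So $s$ vanishes at all common zeros of $P,\xi P,\dots,\xi^\mu P$. By the effective Nullstellensatz \cite{Kol}, $s^e$ lies in the ideal of $B$ that they generate, for some $e\le d^C$. All these generators have order at least $\ord P(x)$. Hence $\ord P(x)\le e\ord s$.
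\end{proof}

The next lemma is the arithmetic core of the paper. It combines the expansion of a twist as a $p$-adic power series in $D$, familiar from $p$-adic modular forms \cite{Katz}, with a pigeonhole argument in the spirit of the determinant method \cite{BP,HB}.

\begin{lemma}\label{L4}
Let $x_1,\dots,x_n\in\operatorname{Frac}\T_m$ generate over $\Qb$ a $D$-stable ring of transcendence degree $t$. There is a $C$ with the following property. Let $N>1$ be a prime power. Suppose given $\nu$ linearly independent monomials of degree at most $d$ in the $\s_ax_i$, $a\in\frac mN\Z$, all of whose non-zero linear combinations have order at most $M$, where $M\ge Nd\ge2$. Then
\[
\nu\le N^C(d\log M)^t .
\]
\end{lemma}

\begin{proof}
Write $x_i=u_i/u_0$ with $u_i\in\T_m$. Let $E$ be a number field containing the coefficients of the $u_i$ and of the polynomials expressing the $Dx_i$. After multiplying the $x_i$ by an integer, their Gauss norms are at most $1$ at all finite places. Let $p\mid N$, put $L=E(e^{2\pi i/N})$, and fix a place of $L$ over $p$, with Gauss norm $|\cdot|$.

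Put $H_j=\binom{mD}j$. The map $x\mapsto\sum H_jx\,T^j=x(z(1+T))$ is a ring homomorphism. For integral series, and therefore for their quotients, we have $|H_jx|\le|x|$ and
\[
\s_ax=\sum_{j\ge0}(\zeta-1)^jH_jx,\qquad \zeta=e^{2\pi ia/m},\quad|\zeta-1|\le|p|^{1/N}.
\]
Moreover $H_jx_i$ is a polynomial in $x$ of degree at most $1+Cj$. Let $k\ge1$, and let $W$ be the $L$-space of polynomials in $x$ of degree at most $d+CNk$. Each of our monomials lies within $|p|^k$ of the unit ball of $W$. We have $\dim W\le C(d+Nk)^t$, and the unit ball has at most $p^{k[L:\Q]\dim W}$ classes modulo $p^k$.

Suppose that $M^{d\nu}$ exceeds this number. Then some non-zero combination $\Phi$ of the monomials, with integer coefficients of size at most $M^d$, has $|\Phi|\le|p|^k$. The series $\Phi\prod_{a\bmod m}(\s_au_0)^d$ has integral coefficients, and its first non-zero coefficient $\alpha$ has index at most $CM$. Counting the possible orders gives $\nu\le M+Cd+1$. By temperedness, all conjugates of $\alpha$ are therefore at most $M^{CNd}$ in absolute value. Hence
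\[
p^k\le|N_{L/\Q}\,\alpha|\le M^{C_1N^2d},
\]
with $C_1$ independent of $k$. Choose for $k$ the least integer violating this inequality. Then $M^{d\nu}\le p^{k[L:\Q]\dim W}$, while $k\log p\le CN^2d\log M$. This gives $\nu\le CN^3\dim W\le N^C(d\log M)^t$.
\end{proof}

\begin{proposition}\label{P1}
Let $f\in\FF$ be of linear type, and let $K$ be the differential field generated over $\Qb$ by $q,E_2,E_4,E_6,f$. Then $\s_aK$ is algebraic over $K$ for every $a\in\Q$.
\end{proposition}

\begin{proof}
Choose $m$ with $f\in\operatorname{Frac}\T_m$. The field $K$ is the fraction field of a ring as in Lemma~\ref{L4}. The elements of $\s_aK$ are of linear type, because $\s_aF_0$ is algebraic over $F_0$. Suppose that some $\s_ax_i$, with $a\in\frac mN\Z$ and $N$ a prime power, is transcendental over $K$. Then we can take $\nu\ge d^{t+1}/(t+1)!$ and, by Lemma~\ref{L3}, $M=d^C$. This contradicts Lemma~\ref{L4} for large $d$. Finally, every rational number is a sum of such $a$'s.
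\end{proof}

The next proof produces many independent counterexamples from a single one, an idea taken from \cite{CDT}.

\begin{proposition}\label{P2}
If $y\in\FF$ is algebraic over $F_0$, then $y\in F_m$ for some $m$.
\end{proposition}

\begin{proof}
We may assume that $y$ is integral over $R_0$ and lies in $\operatorname{Frac}\T_m$. By Lemma~\ref{L2}, it suffices to show that $F(y)/F$ is unramified at every interior place. Suppose that it ramifies at $v$.

Let $S$ be the set of $a\in\Q$ such that it ramifies at $\s_av$. This set has period $m$ and has no accumulation point in $\R$. That is clear if $v$ is a point. If $v$ is a prime, $S$ is a finite union of cosets of $\{a:\s_av=v\}$, which is discrete by Lemma~\ref{L1}(c). So $S$ has a finite number $s$ of classes modulo $m$.

For a prime $N$, choose successively $a_1,\dots,a_r\in\frac mN\Z$, with $N/s\le r\le N$, such that $a_i-a_j\notin S$ for $j<i$. At $\s_{a_i}v$ the field $F(\s_{a_i}y)$ is ramified, while the fields $F(\s_{a_j}y)$ with $j<i$ are not. So the $2^r$ square-free monomials in the $\s_{a_i}y$ are linearly independent.

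Let $\Phi\ne0$ be a linear combination of them. Grade $R_0$ by $\deg q=1$ and $\deg E_k=k$, and extend the valuation $-\deg$ to $\Fb$. For $a\in\frac mN\Z$, the functions $\s_aE_4$, $\s_aE_6$ and $\s_aE_2-E_2$ are holomorphic modular forms on $\Gamma(N^2)$. So they satisfy monic homogeneous equations over $\C[E_4,E_6]$. It follows that $\Phi$ is integral over $R_0$ and has at most $C^N$ conjugates, each of degree at most $CN$ and of non-negative order. Its norm is thus a polynomial of degree at most $C^N$, and Lemma~\ref{L3} gives $\ord\Phi\le C^N$.

Apply Lemma~\ref{L4} to generators of $\Qb(q,E_2,E_4,E_6,y)$ that include $y$. It gives $2^{N/s}\le N^C$, which is false for large $N$.
\end{proof}

\section{Equivariant differential modules}\label{S6}

An \emph{equivariant module} over $F$ is a finite-dimensional differential module with a semilinear action of $\GG$ commuting with $D$, such that each vector is fixed by a subgroup of finite index in $\Gt$. Over $F'$ we make the same definition with $G$ in place of $\GG$.

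\begin{theorem}\label{T3}
Every non-zero equivariant module $V$ over $F$ contains a $D$-stable line. Consequently, as a differential module, $V$ is a successive extension of modules of rank one.
\end{theorem}

The second statement follows from the first, since the sum of all $D$-stable lines is $\GG$-stable.

For the proof we must bound the action at the boundary. We use four invariant degree functions, that is, negatives of valuations:
\begin{enumerate}
\item on $F$, the degree in $z$;
\item on $F$, the degree in $z^{-1}$;
\item on $F'$, $\deg\sum u_{ab}\,\om^{ma}E_2^b=\max(a+2b)$;
\item on $F'$, $\deg\sum u_{ab}\,\om^{ma}E_2^b=\max(-a-b)$.
\end{enumerate}
Here $a\in\frac1m\Z$ and the maxima run over the non-zero $u_{ab}\in\M$. A degree function on a module is one of the form $\deg\sum x_ie_i=\max(\deg x_i+d_i)$, for some basis $(e_i)$ and some $d_i\in\Q$. Any two can be written in this form with the same basis.

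\begin{lemma}\label{L5}
In each of the four cases the action on an equivariant module $V$ is bounded: $\deg gx\le\deg x+C$ for all $g$ and $x$.
\end{lemma}

\begin{proof}
\emph{Cases (1)--(3).} The derivation $D$ raises degrees in the field by at most $e$, where $e=0,0,2$ respectively. The associated graded ring is equivariantly a differential subring of $F$, namely $F'[z^{\pm1}]$ or $\M(E_2/\om^{2m})[\om^{\pm1}]$. So its invariants and its constants both equal $\C$.

Take a cyclic vector $y$, with $D^ry=\sum_{i<r}a_iD^iy$. Let $\mu$ be the maximum of $e$ and the numbers $\deg a_i/(r-i)$, and give $D^iy$ the degree $i\mu$. Then $D$ has degree at most $\mu$ on $V$.

Suppose that $\mu>e$. Then $D$ induces a linear endomorphism of $\gr V$ of degree $\mu$ which is not nilpotent. Its characteristic polynomial is the same for all degree functions for which $D$ has degree at most $\mu$. Indeed, let $B$ be the matrix of $D$ in a basis adapted to two of them. For both, the polynomial is obtained from $\det(X-B)$ by keeping the part of degree $(r-i)\mu$ in the coefficient of $X^i$. So we obtain a non-zero invariant of positive degree, which is impossible. Hence $\mu=e$.

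Now $\gr V$ is a graded differential module of finite length. Compare our degree function with its transform by $g$, in a common basis where the degrees differ by numbers $n_i$. Group the basis vectors according to the value of $n_i$. The matrices of $D$ on the two graded modules are block triangular in opposite directions, with the same diagonal blocks. So the composition factors of the second are those of the first, with gradings shifted by the $n_i$.

No factor is isomorphic to a non-trivial shift of itself, since the determinant of an isomorphism would be a constant of non-zero degree. The group permutes the finitely many classes of factors modulo shifts, so it fixes each class. It acts on a class through a homomorphism to $\Q$, hence trivially. Thus each $n_i$ is the shift between two members of a fixed finite list, and is bounded.

\emph{Case (4).} Put $\delta=12mE_2^{-1}D$. Then $\delta\om=\om$, and Ramanujan's formulas show that $\delta$ preserves the valuation ring and kills the residue field. So the completion of $F'$ is $k((\om))$, with $k=\ker D$ and $\delta=\om\,d/d\om$.

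By the Levelt--Turrittin theorem, over a finite Galois extension $V$ becomes $\bigoplus_\alpha L_\alpha\otimes U_\alpha$. Here the $L_\alpha$ have rank one and remain pairwise non-isomorphic over the algebraic closure, and the $U_\alpha$ are unipotent. The lattice in $U_\alpha$ with nilpotent residue gives a degree function on $L_\alpha\otimes U_\alpha$, intrinsic up to an additive constant. The Galois-invariant direct sums of these give degree functions on the completion of $V$, unique up to one constant for each Galois orbit of summands. The group $G$ fixes each orbit, and it changes the constants by homomorphisms to $\R$. So it preserves these degree functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
\emph{Step 1: a finite-dimensional subspace over $\M$.} At a prime there is at most one $D$-stable lattice, because $D$ raises pole orders. The primes with no such lattice form a finite stable set, which is empty. The intersection $\Lambda$ of all these lattices is non-zero, is $\GG$-stable, and lies in a finitely generated $A$-module.

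By cases (1) and (2) of Lemma~\ref{L5}, the vectors $\rho_ax$, for a given $x\in\Lambda$, span a finite-dimensional $F'$-space. The $\rho_a$ are commuting $F'$-linear maps of finite order. So they have a non-zero common eigenspace $V'\subset V$. Vectors of $V'$ that are independent over $F'$ are independent over $F$. Thus $V'$ is an equivariant module over $F'$.

Form $\Lambda'\subset V'$ in the same way and take $0\ne x\in\Lambda'$. By cases (3) and (4), the coordinates of all $gx$ involve, after clearing one denominator, only monomials $\om^{ma}E_2^b$ with
\[
b\ge0,\qquad a+2b\le C,\qquad a+b\ge-C .
\]
There are finitely many of these. So $V'$ contains a non-zero finite-dimensional $G$-stable $\M$-subspace $U$, which we take minimal.

Let $s$ be a column vector whose $r$ entries form a basis of $U$, and write $gs=J_gs$ with $J_g\in GL_r(\M)$. We have the following form of Schur's lemma:
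\begin{equation}\label{Schur}
T\in M_r(\M\om^i),\quad gT=J_gTJ_g^{-1}\ \text{ for all }g\quad\Longrightarrow\quad T\text{ is a complex scalar.}
\end{equation}
Indeed, a non-zero $T$ is invertible by minimality. Its characteristic polynomial is invariant, so it has constant coefficients. Hence $i=0$, and we may subtract an eigenvalue.

\emph{Step 2: an invariant connection.} Ordering monomials by weight and then by depth defines a $G$-invariant valuation on $F'$ with residue field $\M$. A stable subspace of $U\otimes_\M F'$ reduces to a stable subspace of $U$ of the same dimension. So $U\otimes F'$ is simple under $G$, and it embeds in $V'$.

Let $S_j$ be the $F'$-span of the entries of $s,Ds,\dots,D^js$, with $S_{-1}=0$. The map $D^j\colon S_0\to S_j/S_{j-1}$ is linear, equivariant and surjective, hence bijective or zero. Let $n$ be the first index for which it is zero, and write $D^ns\equiv nB\,D^{n-1}s$ modulo $S_{n-2}$. Applying $g$ gives
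\begin{equation}\label{conn}
(gB)J_g=J_gB+DJ_g .
\end{equation}
Expand an element of $F'$ in decreasing weights, keep the part of weight $2$, and take its polynomial part in $E_2$. This projection is $\M$-linear and equivariant, and it fixes the entries of $DJ_g$. So we may assume that $B$ has entries in $A'$ of weight $2$. If $B$ has positive depth, \eqref{Schur} applies to its leading coefficient. Hence $B=B_0+\lambda E_2$, with $\lambda\in\C$ and $B_0\in M_r(\M\om^{2m})$.

\emph{Step 3: $r=1$.} Consider the system $DT=[B_0,T]$ on $\Hh$. By \eqref{conn}, it is preserved by $T\mapsto J_g^{-1}(T\circ\gamma)J_g$. The points where some solution is not meromorphic form a closed discrete stable set, which is empty. The system is isomorphic to its pullback under $\tau\mapsto4\tau$, which multiplies its slopes at $\infty$ by $4$. So it is regular singular there.

The centre of $G$ acts trivially on the $r^2$-dimensional space of solutions, by \eqref{Schur}. We thus have a representation of $PSL_2(\Q)$. Every finite-dimensional complex representation of $SL_2(\Q)$ is algebraic \cite{St}, so ours is a sum of representations $\Sym^{2i}$.

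Parametrize a summand as $P\mapsto T_P$, where $P$ runs over polynomials of degree at most $2i$. Put $T(\tau)=T_{(X-\tau)^{2i}}(\tau)$. This is non-zero, because independent solutions have independent values at a regular point. It satisfies $T|_{-2i}\gamma=J_gTJ_g^{-1}$. Since $J_g=1$ on a subgroup of finite index in $\Gt$, the entries of $T$ are modular of weight $-2i$. They are meromorphic at $\infty$ by regularity, and hence at all cusps. By \eqref{Schur}, $i=0$ and $T$ is a scalar. As this holds for every summand, $r=1$.

\emph{Step 4.} The complex vector space $\{x\in V':gx=J_gx\text{ for all }g\}$ contains $s$. It is finite-dimensional because $(F')^G=\C$, and it is stable under $D-B$ by \eqref{conn}. An eigenvector spans a $D$-stable line.
\end{proof}

\section{Equations of order one}\label{S7}

For a torsion-free subgroup $\Gamma$ of finite index in $SL_2(\Z)$, the Eichler--Shimura isomorphism identifies $H^1(\Gamma,\Sym^\ka)$ with $M_{\ka+2}(\Gamma)\oplus\overline{S_{\ka+2}(\Gamma)}$. It is compatible with restriction and conjugation. Call a class \emph{invariant} if each of its $SL_2(\Q)$-conjugates agrees with it on a subgroup of finite index. Then \emph{every invariant class is zero}, because no non-zero form of positive weight is invariant under $SL_2(\Q)$.

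\begin{lemma}\label{L6}
Let $a\in F$. If $ga-a\in\Q\,D\log F^\times$ for all $g\in\GG$, then $a\in\C+\Q\,D\log F^\times$.
\end{lemma}

\begin{proof}
At each prime $P$ there is an $r_P\in\Q$ such that $a-r_PD\log P$ is regular, since the exceptions form a finite stable set. Subtracting, we may assume that $a\in A$. Then $ga-a=D\log c_g$ with $c_g\in A^\times\otimes\Q$. The exponents of $\om$ and $z$ in $c_g$ are homomorphisms $\GG\to\Q$, so they vanish. Thus $ga-a\in\Q\,D\log\M^\times$, which has weight $2$ and depth $0$. By Lemma~\ref{L1}, after subtracting a constant we have $a=\lambda E_2+a_0$, with $\lambda\in\C$ and $a_0\in\M\om^{2m}$.

At each point of $\Hh$, the form $a\,dq/q$ has at most a simple pole with rational residue, since the exceptions form a closed discrete stable set. The expansion of $4a(4\tau)-a(\tau)$ at $\infty$ has no polar part and has a rational constant term. So the same holds for $a$, and then for every $ga$. The residue of $a_0\,dq/q$ at a cusp of width $h$ therefore lies in $\Q-h\lambda$. The residue theorem gives $\lambda\in\Q$. Since $E_2=D\log\Delta$, we may assume that $\lambda=0$.

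The periods of $a\,d\tau$ now define an invariant homomorphism $\Gamma\to\C/\Q$. Its composite with every $\Q$-linear map $\C/\Q\to\C$ vanishes. So all periods lie in $\frac1n\Z$ for some $n$, and $\exp(2\pi in\int a\,d\tau)\in\M$.
\end{proof}

\begin{lemma}\label{L7}
Let $c\in\C$ and $b\in F$, and let $\chi$ be a character of $\GG$. If $gb-\chi(g)b\in(D-c)F$ for all $g$, then $b\in(D-c)F+\C z^l$ for some $l\in\Z$.
\end{lemma}

\begin{proof}
As before, for each prime $P$ there is a $\psi_P\in F$ such that $b-(D-c)\psi_P$ is regular at $P$. Consider the $\varphi\in A$ for which some $\psi\in F$ has the same polar part as $\varphi\psi_P$ at every $P$. They form a non-zero ideal. It is $D$-stable, since $(D-c)\psi-\varphi b$ serves for $D\varphi$. So it contains $1$, and we may assume that $b\in A$. Then $gb-\chi(g)b=(D-c)c_g$ with $c_g\in A$.

Decompose $b$ according to powers of $z$. Using the $\rho_a$, we see that all components but at most one lie in $(D-c)A$. Divide the remaining one by its power of $z$ and change $c$ accordingly. We are reduced to $b\in A'$ with $gb-b=(D-c)c_g$ for $g\in G$, where $c_g\in A'$.

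Suppose that $c\ne0$. Put $\psi=-\sum_{n\ge0}c^{-n-1}D^nb$, a formal sum of components $\psi_w$ of increasing weight. Then $g\psi-\psi=c_g$ is a finite sum. Let $w$ be positive and larger than the weights occurring in $b$. Then $\psi_{w+2n}=c^{-n}D^n\psi_w$, so $D^n(g\psi_w-\psi_w)=0$ for large $n$. Hence $\psi_w$ is invariant, and therefore zero. So $\psi\in A'$ and $b=(D-c)\psi$.

Suppose now that $c=0$. We may take $b$ and $c_g$ of pure weights $\ka+2$ and $\ka$. If $hE_2^r$ has weight $\ka$, with $h$ modular, then
\begin{equation}\label{depth}
D(hE_2^r)=\frac{\ka-r}{12}\,hE_2^{r+1}+(\text{terms of lower depth}).
\end{equation}
If $\ka\notin\Z_{\ge0}$, we can therefore reduce $b$ to depth $0$. Then \eqref{depth} forces $c_g=0$, so $b$ is constant.

If $\ka\in\Z_{\ge0}$, we can reduce $b$ to $b_0+b_1E_2^{\ka+1}$ with $b_0,b_1$ modular. By \eqref{depth}, both $c_g$ and $Dc_g$ have depth at most $\ka$. So $b_1$ is an invariant of weight $-\ka$, and it vanishes if $\ka>0$. If $\ka=0$, it vanishes by the residue argument of Lemma~\ref{L6}, with ``zero'' in place of ``rational'' and with poles of higher order allowed.

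Thus $Dc_g$ has depth $0$. Bol's identity and \eqref{depth} give $c_g=D^\ka h_g$ with $h_g$ modular of weight $-\ka$. A $(\ka+1)$-fold primitive of $b$ is meromorphic on $\Hh$, since the exceptional points form a closed discrete stable set. Its period class in $H^1(\Gamma,\Sym^\ka)$ is invariant, hence zero. So the primitive can be chosen modular of weight $-\ka$. It is meromorphic at the cusps because $b$ is. Hence $b\in DA'$.
\end{proof}

\section{Algebraicity and the congruence property}\label{S8}

We can now prove Theorem~\ref{T2}. Let $f\in\FF$ be of linear type, and let $K$ be as in Proposition~\ref{P1}.

\begin{proposition}\label{P3}
The field $K$ is algebraic over $F_0$.
\end{proposition}

\begin{proof}
\emph{The symmetry.} Let $P$ be the Picard--Vessiot hull of $K\Fb$ over $\Fb$. This is the field generated by the conjugates of $K\Fb$ in any Picard--Vessiot extension containing it, and it is unique up to isomorphism. Its Galois group $\mathcal G$ is connected. Let $\Omega$ be an algebraic closure of $P$. Let $\mathcal A$ be the group of differential automorphisms of $\Omega$ that induce an element of $\GG$ on $F$.

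We claim that $\mathcal A\to\GG$ is surjective, for every $m$. By Proposition~\ref{P1}, the field $K\,\s_aK\,\Fb$ is algebraic over both $K\Fb$ and $\s_aK\,\Fb$. So its hull is algebraic over each of their hulls. These two hulls are isomorphic by an extension of $\s_a$. Hence the automorphism $\s_a$ of $\Fb$ extends to $\Omega$.

Next, $P=P_1\otimes_{F_1}\Fb$, where $F_1/F_0$ is finite and $P_1/F_1$ is a Picard--Vessiot extension. So $\Gal(\Fb/F_1)$ extends to $\Omega$, fixing $P_1$. The image of $\mathcal A$ therefore contains a subgroup of finite index in $\Gt$. The claim follows from Lemma~\ref{L1}(a).

\emph{The group $\mathcal G$ is solvable.} Let $\bar{\mathfrak g}$ be the space of $\Fb$-linear derivations of $\Omega$ that commute with all differential automorphisms of $\Omega/\Fb$. These are the $\mathcal G$-invariant derivations of $P/\Fb$. With $D$ acting by commutators, they form the differential module corresponding to the adjoint representation of $\mathcal G$.

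The group $\mathcal A$ acts semilinearly on $\bar{\mathfrak g}$, through its action on $\Fb$. A basis coming from $P_1$ is fixed by $\Gal(\Fb/F_1)$. By Galois descent, the invariants under $\Gal(\Fb/F)$ form an equivariant module that spans $\bar{\mathfrak g}$. By Theorem~\ref{T3}, the adjoint representation is triangular. So $\mathcal G$ is solvable.

\emph{First-order equations solvable in $\Omega$.} Let $X$ be the $\Q$-space of classes $a\in\Fb/D\log\Fb^\times$ such that $Dy=ay$ has a non-zero solution in $\Omega$. For $c\in\C$, let $Y_c$ be the $\C$-space of classes $b\in\Fb/(D-c)\Fb$ such that $(D-c)y=b$ has a solution in $\Omega$. Independent classes have algebraically independent solutions (Kolchin--Ostrowski), so these spaces are finite-dimensional.

The group $\mathcal A$ acts on each of them. The action of $\Gal(\Fb/F)$ cuts out a finite extension of $F$ that is stable under $\mathcal A$. Its set of ramified interior places is $\GG$-stable, hence empty. By Lemma~\ref{L2}, the Galois action becomes trivial when $m$ is enlarged. Taking traces and norms, we can then represent the classes, and the relations between them, over $F$.

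Now $\GG$ acts on the space. Some $n(a)$ with $a\ne0$ acts trivially, and hence so does its normal closure $G$. The divisible torsion group $\{\rho_a\}$ acts trivially on $X$ and diagonalizably on $Y_c$. By Lemma~\ref{L6}, every class in $X$ is represented by a constant. By Lemma~\ref{L7}, $Y_c$ is zero for $c\notin\Q$ and is contained in the span of $q^c$ for $c\in\Q$.

\emph{Conclusion.} Suppose that $K\Fb\ne\Fb$. Homogeneous spaces of connected solvable linear groups are affine. So $K\Fb$ contains an element of the Picard--Vessiot ring outside $\Fb$. By the Lie--Kolchin theorem, it then contains a $y\notin\Fb$ with $Dy=ay+b$, where $a,b\in\Fb$.

The class of $a$ lies in $X$. After dividing $y$ by an element of $\Fb$, we may assume that $a=c$ is constant. After subtracting an element of $\Fb$, we may assume that $(D-c)y\in\C q^c$. But $y$ is a Puiseux series, so it must be a constant multiple of a rational power of $q$. This lies in $\Fb$, a contradiction.
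\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Propositions~\ref{P2} and~\ref{P3}, $f\in F_m$ for some $m$. Modular curves and their expansions at $\infty$ are defined over $\Qb$, so we may work with algebraic coefficients. The extension $\M(\om)/\C(E_4,E_6)$ is Galois, and its Galois group preserves weights. Hence the subfield $\Qb(z,E_2,E_4,E_6,f)$ of $\FF$ is generated by $z$, $E_2$ and meromorphic modular forms $h\in\FF$ of rational weight $\ka$. It suffices to show that $2\ka\in\Z$ and that $h/\eta^{2\ka}$ is a congruence modular function.

First let $u\in\M\cap\FF$. Multiply it by a polynomial in $j$, a power of $\Delta$ and an integer, so that it becomes a holomorphic modular form integral over $\mathcal O_E[[z]]$, for some number field $E$. This ring is integrally closed, and the form lies in its fraction field. So the form has integral coefficients. By \cite[Theorem~1.0.1]{CDT} and its extension to number fields given there, a form of integral weight with such an expansion is modular for a congruence subgroup. Thus $\M\cap\FF$ lies in the field $\M^c$ of congruence modular functions.

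It remains to show that $2\ka\in\Z$. Since $\s_ah/h\in\M\cap\FF$, the line $\M^ch$ is stable under all $n(a)$ and some $n^-(b)$. So it is stable under $G$. Also, $h^m$ lies in the graded ring $M^c_*$ of meromorphic congruence forms of integral weight. The closure of $SL_2(\Q)$ in the automorphism group of $M_*^c$ is $SL_2(\mathbb A_f)$, where $\mathbb A_f$ denotes the finite adeles. Hence the closure of $G$ in the automorphism group of $M^c_*[h]$ is a finite topological central extension of $SL_2(\mathbb A_f)$.

By Moore \cite{Moo}, the Steinberg symbol $c(\cdot,\cdot)$ of such an extension is a product of powers of local Hilbert symbols. In particular it is bimultiplicative. So $w=n(1)n^-(-1)n(1)$ satisfies $w^8=c(-1,-1)^2=1$ in this extension. In $G$, on the other hand, $w^4$ multiplies forms of weight $\ka$ by $e^{2\pi i\ka}$, as one sees on $\eta^{2\ka}$. Hence $2\ka\in\Z$.
\end{proof}

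\section{Holomorphic solutions}\label{S9}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Theorem~\ref{T2}, $f$ is a rational function, defined over $\Qb$, on
\[
\mathcal X=(\Gamma\backslash\Hh)\times\C\times\C^\times\times\C^\times ,
\]
evaluated along $\varphi(\tau)=(\Gamma\tau,E_2,\eta,z)$. Here $\Gamma=\Gamma(N)$, $24\mid N$ and $z=q^{1/N}$. Let $Z$ be its polar divisor. We must show that $Z$ is defined by a polynomial in $z$.

By (N2), a point of $\varphi(\Hh)\cap Z$ would be a generic point over $\Qb$ of a component of $Z$, and $f$ would have a pole there. So $\varphi(\Hh)$ avoids $Z$. In particular $Z$ contains no fibre over $\Gamma\backslash\Hh$. It is therefore defined by a polynomial $\Psi$ in $E_2,\eta^{\pm1},z$ whose coefficients are modular functions on $\Gamma$. Near any point of $\Hh$ we scale $\Psi$ so that its coefficients are holomorphic and do not all vanish.

\emph{The part $\Psi^+$ of highest weight.} Let $x,x'\in\R$. Choose $\gamma\in\Gamma$ with $c\to\infty$, $-d/c\to x$ and $a/c\to x'$. After rescaling, the zero-free functions $\Psi(\varphi(\gamma\tau))$ converge to
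\[
\Psi^+\Bigl(\tau;\ E_2(\tau)+\frac6{\pi i(\tau-x)},\ \eta(\tau),\ \zeta\Bigr),\qquad\zeta=e^{2\pi ix'/N}.
\]
By Hurwitz's theorem, this function is zero-free or identically zero.

Suppose that $\Psi^+$ has positive depth, and fix a general $\zeta$. Write its roots in the variable $E_2$ as $E_2(\tau)+6/(\pi i(\tau-w))$. Then $w$ is a finitely-valued $\Gamma$-equivariant function of $\tau$. No branch is constant, since $\Gamma$ has no finite orbit on $\mathbb P^1(\C)$. So $w$ takes no real value and, being open, omits $\infty$ too.

At a cusp, moved to $\infty$, the function $w-\tau$ is meromorphic in a root of $q$. It has no pole, since otherwise $\operatorname{Im}w$ would change sign. So $w\in\Hh$ near every cusp, and hence everywhere. The function
\[
\log\frac{|w-\tau|^2}{\operatorname{Im}w\,\operatorname{Im}\tau}
\]
is then subharmonic on a finite branched cover of $\Gamma\backslash\Hh$ and tends to $-\infty$ at the cusps. This forces $w=\tau$ identically, which is absurd.

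So $\Psi^+$ has depth $0$. Its roots in $z$ are constant, since a non-constant root would take almost all values $\zeta$. We may thus normalize $\Psi^+$ to be a polynomial $R(z)$. The other coefficients of $\Psi$ then have no poles in $\Hh$, since at a pole the locally scaled limit above would vanish.

\emph{The lower terms.} We now have a zero-free function
\[
\Psi=R(z)+\sum h\,E_2^b\,z^l
\]
on $\Hh$, where each $hE_2^b$ has weight $\ka<0$ and $h$ is a weakly holomorphic modular form. Suppose that the sum is not empty. Then some $h$ has a pole at a cusp. Choose $\gamma\in SL_2(\Z)$ with $\gamma\infty=a/c$ in the class of this cusp, $c$ large, and $R(e^{2\pi ia/cN})\ne0$. Put $\Phi(\tau)=\Psi(\gamma\tau)$ and $t=\tau+d/c$, and let $\nu>0$ be the highest order of a pole of an $h$ at that cusp.

Up to an exponentially small error as $\operatorname{Im}\tau\to\infty$, the function $q^\nu\Phi$ equals
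\[
\sum\alpha_{\ka,b,l}\,(ct)^\ka\Bigl(1+\frac6{\pi it}\Bigr)^bz(\gamma\tau)^l .
\]
The $\alpha$'s are not all zero, and they take finitely many values as $\gamma$ varies in a coset of $\Gamma$. For large $c$ this sum is a non-zero convergent series in $t^{-1/2}$. Indeed, $z(\gamma\tau)$ is transcendental over $\C(t)$, and for each $l$ the largest $\ka$ dominates.

So the harmonic function $\log|q^\nu\Phi|$ is $O(\log y)$ at $\tau=iy$. It is bounded above for $\operatorname{Im}\tau\ge1$. It is bounded on the line $\operatorname{Im}\tau=1$, because $\Phi$ tends to $R(e^{2\pi ia/cN})$ along every horizontal line. By the Poisson representation, it is bounded for $\operatorname{Im}\tau\ge1$. But its limit along $\operatorname{Im}\tau=y$ is a constant minus $2\pi\nu y$. This contradiction shows that $\Psi=R(z)$. Hence $R(z)f$ is regular on $\mathcal X$, which is the assertion.
\end{proof}

\section{Application: modular linear differential equations}\label{S10}

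For modular operators the growth condition is automatic, and the rational functions disappear. The following answers \cite[Question~7.4.3]{CDT}.

\begin{corollary*}
Let $f\in\Z((q^{1/N}))$ be holomorphic on $\Hh$ and satisfy an MLDE on $SL_2(\Z)$ acting in weight $k\in\Z$. Then $f$ is a finite sum of weakly holomorphic quasimodular forms of integral weights on a congruence subgroup.
\end{corollary*}

\begin{proof}
The function $u=f/\eta^{2k}$ satisfies a linear differential equation over $\C(j)$. As a series in a root of $1/j$, it converges near $0$ and becomes integral after rescaling the variable. So it is a $G$-function. By the theorems of Chudnovsky and Katz \cite{And}, its minimal equation is regular singular with rational exponents. The forms $f|_k\gamma$ therefore span a logarithmic vector-valued modular form on which $\tau\mapsto\tau+1$ has eigenvalues of modulus one. For large $n$, the polynomial growth estimate of Knopp and Mason \cite{KM} shows that $\Delta^nf$ is tempered. So Theorem~\ref{T1} applies.

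Put $\partial=\eta^{-4}D$. The $\partial^iu$ span a finite-dimensional space over $\M$. So $u$ has no pole at any prime, and lies in $A$. It has no component involving $z^l$ with $l\ne0$, because on such a component $\partial$ lowers the lowest weight by $2$. It has no component of non-integral weight, because there $\partial$ raises the depth indefinitely, by \eqref{depth}.
\end{proof}

By Arakawa and Kawasetsu \cite{AK}, the normalized character of a simple ordinary module over a quasi-lisse vertex operator algebra satisfies a monic MLDE. Whenever its leading exponent is rational, such a character is therefore a sum of weakly holomorphic quasimodular forms on a congruence subgroup.

\end{document}
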